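\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\T{\mathbb T}
\def\B{\mathcal B}\def\E{\mathcal E}\def\W{\mathcal W}\def\NN{\mathcal N}\def\D{\mathcal D}
\def\d{\mathrm d}\def\e{\mathrm e}\def\x{\mathsf x}\def\m{\mathfrak m}
\def\HS{\mathrm{HS}}\def\lo{\mathrm{lo}}\def\hi{\mathrm{hi}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Absolutely continuous spectrum of two-dimensional topological crystals beyond the short-range condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that there is an absolute constant $\gamma_0<1$ such that no perturbation of size $O(|x|^{-\gamma_0})$ can remove the absolutely continuous spectrum of a periodic Schr\"odinger operator on a connected two-dimensional topological crystal. Both the potential and the measure may be perturbed, and only the size of the perturbation is restricted. If the Bloch variety is irreducible up to flat bands, the absolutely continuous parts of the perturbed and unperturbed operators are unitarily equivalent. This covers the square, triangular, hexagonal and kagome lattices.
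\end{abstract}

\section{Introduction}

This paper concerns the decay which a perturbation of a crystal must have in order to preserve the absolutely continuous spectrum. We prove that in dimension two the short-range exponent $1$ is not the threshold. There is a smaller exponent, the same for all crystals, which suffices without any condition of regularity, oscillation or randomness.

Parra and Richard \cite{PR} determined the spectral type on an arbitrary topological crystal for short-range perturbations of the measure and of the potential. They also allow a long-range potential if its discrete gradient is short-range. Related results are found in \cite{BS} for $\Z^d$, in \cite{GN} for analytically fibered operators, in \cite{AIM,RT} for modifications of the graph, and in \cite{Ta} for modified wave operators. None of these works covers a general potential of size $|x|^{-\gamma}$ with $\gamma<1$.

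On the line such potentials are well understood. The absolutely continuous spectrum survives for $\gamma>3/4$ \cite{Ki}, and in fact for $\gamma>1/2$ \cite{CK,Re,DK}. Simon \cite{Si} conjectured a multidimensional analogue. The known positive results require randomness, as in Bourgain's theorem on $\Z^2$ \cite{Bo}, or some other structure such as oscillation or bounds on derivatives; see \cite{LNS} and the survey \cite{De}. Becker and Yang \cite{BY} have recently disproved Simon's conjecture in $\R^d$, $d\ge2$. We know of no published result in dimension larger than one, even on $\Z^2$, which derives absolutely continuous spectrum from the bound $O(|x|^{-\gamma})$ alone for some $\gamma<1$.

At distance $R$ such a perturbation can scatter a wave about $R^{1-\gamma}$ times, so the Born series is of no use. Averaging over the energy is not enough either, since a plane grating $\cos(G\cdot x)$ reflects a suitable wave at every energy of an interval. We therefore let the wave scatter freely inside an arc of the Fermi curve, and we let this arc grow slowly with the distance. We then show that almost nothing leaves the arc. This rests on a curvature property of quadrilaterals inscribed in Fermi curves. The property fails for the Euclidean Laplacian. It holds for crystals because their complex Fermi curves go to infinity with rational slopes.

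Several of our tools are borrowed. Fourier restriction bounds and averages over the energy go back in this subject to \cite{Ki,Bo}. Wave packets are used as in \cite{CF}. The proof of Lemma \ref{lem_smooth} adapts the usual $TT^*$ argument for the smoothing of averages over curves, see \cite{CNSW}; related quadrilinear inequalities appear in \cite{Ch}. The study of Fermi curves through their points at infinity is developed in \cite{GKT}.

Section \ref{sec_main} contains the main theorem. In Section \ref{sec_bloch} we define admissible points of the Bloch variety and prove that they are generic. Section \ref{sec_chords} turns admissibility into estimates on chords of the Fermi curve. In Section \ref{sec_oneway} we define the evolution inside the arc and bound what escapes from it. The main theorem is deduced in Section \ref{sec_proof}.

\section{Framework and main result}\label{sec_main}

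Let $X$ be a two-dimensional topological crystal \cite{Su,PR}, that is, a graph with a free action of $\Z^2$ and a finite quotient. We assume that $X$ is connected. It need not be planar. After choosing a fundamental cell of $J$ vertices, we write $[\x]\in\Z^2$ for the cell of a vertex $\x$. An oriented edge $\e$ has origin $o(\e)$, end $t(\e)$ and reverse $\bar\e$, and $[\e]:=[o(\e)]$. A measure $m$ is a strictly positive function on vertices and on unoriented edges. It defines in $l^2(X,m)$ the Laplacian
\[
[\Delta(X,m)f](\x)=\sum_{o(\e)=\x}\frac{m(\e)}{m(\x)}\big(f(t(\e))-f(\x)\big).
\]
For a periodic measure $m_0$, a real periodic function $U_0$, a second measure $m$ and a real function $U$ we set
\[
H_0=-\Delta(X,m_0)+U_0,\qquad H=-\Delta(X,m)+U .
\]

Multiplication by $m_0^{1/2}$, respectively $m^{1/2}$, transfers these operators to $\ell^2:=\ell^2(\Z^2;\C^J)$. We use the Fourier transform $\hat u(\xi)=\sum_xe^{-ix\cdot\xi}u(x)$, with $\xi\in\T^2=\R^2/2\pi\Z^2$. It turns $H_0$ into multiplication by a Hermitian matrix $h(\xi)$ whose entries are trigonometric polynomials \cite[Sec.~4]{PR}. The function $P(\xi,E)=\det(h(\xi)-E)$ is a polynomial in $E$ and in $z_j^{\pm1}=e^{\pm i\xi_j}$. Its zero set $\B\subset(\C^*)^2\times\C$ is the \emph{Bloch variety}. A component of the form $\{E=\mathrm{const}\}$ is a \emph{flat band}.

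The number $E_0=\min\sigma(H_0)$ is a simple eigenvalue of $h(0)$, see Lemma \ref{lem_bottom}. Hence exactly one irreducible component $\B_0$ of $\B$ contains the point $\xi=0$, $E=E_0$, and the corresponding factor of $P$ is simple. We set
\[
\Sigma_0=\big\{E\mid E\text{ is a simple eigenvalue of }h(\xi)\text{ for some }\xi\in\T^2\text{ with }(\xi,E)\in\B_0\big\}.
\]
This set is semi-algebraic, so it is a finite union of intervals. It contains $[E_0,E_0+\varepsilon]$ for some $\varepsilon>0$.

\begin{Theorem}\label{thm_main}
There is an absolute constant $\gamma_0<1$ with the following property. Let $X$ be any connected two-dimensional topological crystal, and assume that for some $C$
\begin{equation}\label{hyp}
\Big|\frac{m(\e)}{m(o(\e))}-\frac{m_0(\e)}{m_0(o(\e))}\Big|\le C\langle[\e]\rangle^{-\gamma_0},\qquad
|U(\x)-U_0(\x)|\le C\langle[\x]\rangle^{-\gamma_0}.
\end{equation}
Then the following assertions hold:
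\begin{enumerate}
\item $H$ has absolutely continuous spectrum of infinite multiplicity at almost every energy of $\Sigma_0$.
\item If every component of $\B$ other than $\B_0$ is a flat band, the absolutely continuous parts of $H$ and $H_0$ are unitarily equivalent. In particular $\sigma_{ac}(H)=\sigma_{ac}(H_0)$.
\end{enumerate}
\end{Theorem}

The hypothesis of the second assertion holds on the square and triangular lattices with an arbitrary periodic potential \cite{FLM}. For its validity for generic weights and potentials, see \cite{FL}. It also holds for the usual Laplacians on the hexagonal and kagome lattices. There the non-flat factor of $P$ is quadratic in $E$, and its discriminant is a constant multiple of $(1+z_1+z_2)(1+z_1^{-1}+z_2^{-1})$, which is not a square.

\begin{Remark}
The constant $\gamma_0$ given by the proof is very close to $1$, and we have not tried to optimize it. The theorem makes no claim about embedded singular spectrum. Components of $\B$ other than $\B_0$, and other periodic operators of finite range, are covered only where the criterion of Theorem \ref{thm_crit} can be checked.
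\end{Remark}

\section{The periodic operator and its Bloch variety}\label{sec_bloch}

We begin with a well-known fact.

\begin{Lemma}\label{lem_bottom}
For $\xi\in\T^2$, the number $E_0$ is an eigenvalue of $h(\xi)$ only if $\xi=0$. It is then simple, and the lowest eigenvalue of $h(\xi)$ has a positive definite Hessian at $0$.
\end{Lemma}

\begin{proof}
By the Perron--Frobenius theorem the lowest eigenvalue $E_0'$ of $h(0)$ is simple and corresponds to a periodic function $\phi>0$. Let $u$ be a function on $X$ with quasi-momentum $\xi$. The quadratic form of $h(\xi)-E_0'$ at $\phi u$ equals
\[
\tfrac12\sum_{[\e]=0}m_0(\e)\,\phi(o(\e))\phi(t(\e))\,|u(t(\e))-u(o(\e))|^2 .
\]
Join each vertex by paths to its translates by the two generators of $\Z^2$. Summing along these paths gives $h(\xi)-E_0'\ge c\sum_j|e^{i\xi_j}-1|^2$ with $c>0$.
\end{proof}

Let $E_*$ be a simple eigenvalue of $h(\xi_*)$, and let $\lambda(\xi)$ be the analytic eigenvalue with $\lambda(\xi_*)=E_*$. If $\partial_1\lambda(\xi_*)\ne0$, the Fermi curves $\{\lambda=E\}$ are locally parametrized by
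\[
\xi(\eta,E)=\big(\kappa(\eta,E),\eta\big).
\]
If also $\kappa_{\eta\eta}\ne0$, then the slope $s=\kappa_\eta=-\partial_2\lambda/\partial_1\lambda$ and the energy $E$ are local coordinates. We write $\Gamma(s,E)$ for the point with these coordinates and set
\[
\beta(s,E)=1/\kappa_{\eta\eta},\qquad q(s,E)=\kappa_{\eta\eta}^2,\qquad\text{so that}\quad\partial_s\Gamma=\beta\,(s,1).
\]
Derivatives of $\Gamma$, $\beta$ and $q$ are always taken in the coordinates $(s,E)$.

\begin{Definition}
The point $(\xi_*,E_*)$, with $\xi_*=\Gamma(s_*,E_*)$, is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $\partial_1\lambda\neq0$ and $\kappa_{\eta\eta}\ne0$ at this point;
\item[(A2)] $q_E\ne0$ and $\partial_s\partial_E\log|q_E|\ne0$ at this point;
\item[(A3)] near each $\xi'\ne\xi_*$ with $E_*\in\sigma(h(\xi'))$ the eigenvalues of $h$ can be labelled analytically. Each of them, $\mu$, with $\mu(\xi')=E_*$ satisfies $\nabla\mu(\xi')\ne\nabla\lambda(\xi_*)$, and the function $E\mapsto\mu\big(\Gamma(s_*,E)+\xi'-\xi_*\big)-E$ has at $E_*$ a zero of order at most $2$.
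\end{enumerate}
\end{Definition}

For the Euclidean symbol $|\xi|^2$ one finds $q=(1+s^2)^3/E$, so that (A2) fails everywhere. Crystals behave differently.

\begin{Proposition}\label{prop_generic}
Almost every real point $(\xi,E)$ of $\B_0$ at which $E$ is a simple eigenvalue is admissible.
\end{Proposition}

\begin{proof}
The functions $\partial_j\lambda$, $s$, $\kappa_{\eta\eta}$ and the vector fields $\partial_s$, $\partial_E$ are rational on $\B_0$. A proper subvariety of $\B_0$ meets the real points in a null set. For (A1) and (A2) it thus suffices to show that the relevant functions do not vanish identically near $(0,E_0)$.

\emph{Step 1: conditions (A1) and (A2).} Let $|s|<1$ and $E_0<E<E_0+\varepsilon$. By Lemma \ref{lem_bottom} the Fermi curve, dilated by $(E-E_0)^{-1/2}$, converges smoothly to an ellipse as $E\downarrow E_0$. On the ellipse, $\kappa-s\eta$ is the square root of a quadratic polynomial in $s$ without real zeros. Since $\partial_s^2(\kappa-s\eta)=-\beta$, we obtain
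\begin{equation}\label{limq}
(E-E_0)\,q(s,E)\to B(s),
\end{equation}
where $B$ is a positive multiple of the cube of that polynomial. This gives (A1) and $q_E\not\equiv0$.

Suppose that $\partial_s\partial_E\log|q_E|\equiv0$. Then $q_E$ is a function of $s$ times a function of $E$. We integrate from a fixed $E_1$ and use \eqref{limq} to get
\[
q(s,E)=q(s,E_1)+c(E)B(s)
\]
with $c$ continuous and non-constant.

Let $C_E$ be the compact Riemann surface of the irreducible algebraic curve which contains our arc at energy $E$. The functions $z_1$, $z_2$,
\[
s=\frac{\d z_1/z_1}{\d z_2/z_2}\qquad\text{and}\qquad\kappa_{\eta\eta}=i\,\frac{\d s}{\d z_2/z_2}
\]
are meromorphic on $C_E$. On $C_{E_1}$ there is a relation $F(s,q/B(s))=0$, where $F$ is an irreducible polynomial which involves its second variable. Then $F\big(s,q/B(s)-c(E)\big)=0$ on our arc at energy $E$, and hence on all of $C_E$.

The non-constant function $z_2$ has a zero on $C_E$. At this zero $s$ takes the rational value $s_0=\operatorname{ord}z_1/\operatorname{ord}z_2$, and $q=0$ because $\d z_2/z_2$ has a pole. As $B(s_0)\ne0$, we find $F(s_0,-c(E))=0$. No polynomial $F(s_0,\cdot)$ vanishes identically, so $c$ takes only countably many values. This is a contradiction.

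\emph{Step 2: translates of the curves $s=\mathrm{const}$.} We work on a Zariski open part of $\B_0$ which is smooth and on which $\partial_E$ is regular. Call $G\in(\C/2\pi\Z)^2$ \emph{persistent} at a point if $\partial_E^k[P(\xi+G,E)]=0$ there for all $k\ge0$. This condition is algebraic in the point and in $(e^{iG_1},e^{iG_2})$. By Chevalley's theorem, the points which have a persistent $G$ with $P(G,E_0)\ne0$ form a constructible set.

Near $(0,E_0)$ the map $v=\nabla\lambda$ is a holomorphic coordinate on $\B_0$, and the curves $s=\mathrm{const}$ are complex lines through $v=0$. If $G$ is persistent at a point with $|v|$ small, then $P(\xi+G,E)$ vanishes on the corresponding line, and so $P(G,E_0)=0$. The constructible set therefore misses a non-empty open set, and must lie in a proper subvariety. By Lemma \ref{lem_bottom}, the only real persistent $G$ at a point outside this subvariety is $0$.

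\emph{Step 3: condition (A3).} Outside a finite subset of $\T^2$ the eigenvalues of $h$ can locally be labelled analytically \cite[Rem.~5.6]{KP}. Countably many local eigenvalues $\mu$ suffice. We discard the null set of energies formed by their critical values and by the eigenvalues of $h$ on the finite subset.

For a fixed $\mu$, the triples $(s,E,\xi')$ which violate one of the two requirements of (A3) form locally an analytic set. This set is a countable union of analytic manifolds \cite{BM}. Suppose that its projection to the $(s,E)$-plane is not null. By Sard's theorem there is then, on some open set, an analytic section $\xi'=\Gamma+G$ with $G=G(s,E)\ne0$. Put
\[
v=\nabla\lambda(\Gamma),\qquad v'=\nabla\mu(\xi')\ne0,\qquad w=\Gamma_E .
\]
From $\mu(\xi')=\lambda(\Gamma)=E$ we get $v'\cdot\d\xi'=v\cdot\d\Gamma=\d E$. We claim that $G_E\equiv0$. Then $G$ is persistent on an open set, which contradicts Step 2.

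Assume first that $v'\equiv v$. Then $v\cdot\d G=0$, that is, $\d G_1=s\,\d G_2$. Exterior differentiation gives $\d s\wedge\d G_2=0$, and so $G_E=0$.

Assume next that the zero in (A3) has order at least $3$ along the section:
\[
w\cdot v'=1,\qquad w_E\cdot v'+\mu''(w,w)=0 .
\]
The first identity gives $v'\cdot G_E=0$. Its $E$-derivative and the second identity give $\mu''(w,G_E)=0$. Where $G_E\ne0$, the vector $\partial_s\xi'$ is a multiple of $G_E$, since both are orthogonal to $v'$. The $s$-derivative of the first identity then reads $w_s\cdot v'=0$. Now $w_s=\beta_E\,(s,1)$ is non-zero and orthogonal to $v$. So $v'$ is parallel to $v$, and $w\cdot v'=w\cdot v=1$ forces $v'=v$. By the first case the open set $\{G_E\neq0\}$ is empty.
\end{proof}

The next three sections prove the following criterion. In it, $H_0$ may be given by any Hermitian matrix $h$ of trigonometric polynomials, and $S_\nu$ is the shift by $\nu\in\Z^2$.

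\begin{Theorem}\label{thm_crit}
There is an absolute constant $\gamma_0<1$ such that the following holds. Let $(\xi_*,E_*)$ be admissible, and let
\begin{equation}\label{V}
V=V^*=\sum_{|\nu|\le\nu_0}V_\nu(x)S_\nu,\qquad\|V_\nu(x)\|\le C\langle x\rangle^{-\gamma_0}.
\end{equation}
Then $H=H_0+V$ has absolutely continuous spectrum of infinite multiplicity almost everywhere in a neighbourhood of $E_*$.
\end{Theorem}

\section{Chords of the Fermi curve}\label{sec_chords}

We fix an admissible point. After a reflection of $x_1$ we have $\partial_1\lambda(\xi_*)>0$. Let $\Omega=A'\times A$ be a small closed rectangle centred at $\xi_*$, and let $I$ be a small closed interval centred at $E_*$. We require that $\kappa(A\times I)$ lie in the interior of $A'$, and that on $\Omega$ the eigenvalues other than $\lambda$ stay away from $I$. Let $\pi(\xi)$ be the eigenprojection of $\lambda(\xi)$. Once $\Omega$ is fixed, we take a much smaller interval $A_*$ concentric with $A$ and shrink $I$ again. The symbols $\lesssim$ and $\asymp$ allow constants which depend on these choices.

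We denote by $\kappa[\,\cdots]$ the divided differences of $\kappa(\cdot,E)$. Two facts will be used repeatedly.
\begin{itemize}
\item[(F1)] For fixed $E$, the chord map $(\eta,\eta')\mapsto\xi(\eta,E)-\xi(\eta',E)$ is injective off the diagonal, with Jacobian $\asymp|\eta-\eta'|$. This follows from $\kappa_{\eta\eta}\ne0$.
\item[(F2)] The map $(\eta,E)\mapsto\big(\kappa[\eta,\eta+g'],\,\kappa[\eta,\eta+g',\eta+g]\big)$ is bi-Lipschitz on $A\times I$, uniformly for $|g|,|g'|\le|A|$. Indeed, it is $C^1$-close to $(s,\kappa_{\eta\eta}/2)$, and $q_E\ne0$.
\end{itemize}

The first lemma says that two different chords can share an endpoint only for few energies.

\begin{Lemma}\label{lem_bragg}
Let $B\subset A_*$ be an interval and $0<\delta<1$. Let $p:\R\to[0,1]$ equal $1$ on the $\delta$-neighbourhood of $B$, and set $\Pi(\xi)=1_\Omega(\xi)p(\xi_2)\pi(\xi)$. For $R\ge1$, $r\ge R^{-1/2}$ and $s,g'\in\R$ let
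\begin{equation}\label{Z}
Z=\big\{(\eta,E)\in B\times I\mid\eta+g'\in B,\ |\kappa[\eta,\eta+g']-s|\le r\big\}.
\end{equation}
Then, with $\xi=\xi(\eta,E)$ and uniformly in $G\in\T^2$,
\[
\int_ZR^{-1}\big\|\big(h(\xi+G)-E-i/R\big)^{-1}\big(1-\Pi(\xi+G)\big)\big\|^2\,\d\eta\,\d E\lesssim\delta^{-2}r^{1/2}.
\]
\end{Lemma}

\begin{proof}
We use $\sigma=\kappa[\eta,\eta+g']$ and $E$ as coordinates. We may assume that $r\le1$ and that $\sigma$ takes the value $s$. Eigenvalues at a fixed distance from $I$ contribute $O(r)$.

Consider first the points with $\xi+G\in\Omega$, and write $G=(G_1,g)$. The eigenvalue $\lambda$ contributes only if $p(\eta+g)\neq1$, and then $|g|\ge\delta$ and $|g-g'|\ge\delta$. Its contribution to the integrand is $\lesssim R\langle Ru\rangle^{-2}$, where
\[
u=G_1+\kappa(\eta,E)-\kappa(\eta+g,E)=G_1-g\sigma-g(g-g')\,\kappa[\eta,\eta+g',\eta+g].
\]
By (F2) the integral is $O(\delta^{-2}r)$.

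If $\xi+G\notin\Omega$, then $G$ lies in a fixed compact subset of $\T^2\setminus\{0\}$. By (A3) and compactness, we have to integrate finitely many terms $R\langle Ru\rangle^{-2}$ with $u=\mu(\xi+G)-E$. If $A_*$ and $I$ are small enough, each of them satisfies, on a whole coordinate rectangle containing $Z$,
\[
\text{either}\quad|u_E|\gtrsim1,\qquad\text{or}\quad|u_\sigma|\gtrsim1\ \text{ and }\ |u_{EE}|\gtrsim1 .
\]
In the first case we integrate in $E$ first and get $O(r)$. In the second case the set $\{E\mid|u(s,E)|\le Cr\}$ has measure $O(r^{1/2})$, and for each $E$ the integral in $\sigma$ is bounded. For the remaining $E$ we have $|u|\ge r$ on $Z$ if $C$ is large, so the integrand is at most $1$.
\end{proof}

We now turn to quadrilaterals. Let $\xi_i=\xi(\eta_i,E)=\Gamma(s_i,E)$ for $i\in\Z/4\Z$, and put $G_{ij}=\xi_i-\xi_j$. If $E$ varies while $G_{ij}$ is kept fixed, then $\xi_i$ and $\xi_j$ move with the same velocity $w_{ij}$. It is determined by $w_{ij}\cdot\nabla\lambda(\xi_i)=w_{ij}\cdot\nabla\lambda(\xi_j)=1$. Let $\Xi=w_{01}-w_{23}$, and let $\D$ be the derivative in $E$ at fixed $G_{12}$ and $G_{30}$.

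\begin{Lemma}\label{lem_curv}
If $A$ and $I$ are small enough, then
\[
|\Xi\wedge\D\Xi|\asymp|\eta_0-\eta_2|\,|\eta_0-\eta_3|\,|\eta_1-\eta_2|\,|\eta_1-\eta_3| .
\]
\end{Lemma}

\begin{proof}
Let $e(s,E)=1/\partial_1\lambda$, so that $\nabla\lambda=(1,-s)/e$. From $\d(\kappa-s\eta)=e\,\d E-\eta\,\d s$ we get $\eta_E=-e_s$ and $e_{ss}=-\beta_E$. We identify a vector $w$ with the affine function $s\mapsto w^1-sw^2$. Then $w_{ij}$ is the affine function $\ell_{ij}$ which interpolates $e(\cdot,E)$ at $s_i$ and $s_j$, and $\Xi$ is $\ell=\ell_{01}-\ell_{23}$.

For $\{i,j\}=\{1,2\}$ or $\{3,0\}$ we have $\D\eta_i=-\ell_{ij}'$, that is,
\[
\D s_i=\big(e_s(s_i)-\ell_{ij}'\big)/\beta(s_i).
\]
Hence $\Xi\wedge\D\Xi$ is analytic in $(s_0,\dots,s_3,E)$, also where some $s_i$ coincide. For $\{i,j\}=\{0,1\}$ or $\{2,3\}$ we differentiate $\ell_{ij}(s_i)=e(s_i,E)$ and find
\[
(\D\ell_{ij})(s_i)=e_E(s_i)+\frac{\big(e_s(s_i)-\ell'_{i,i-1}\big)\big(e_s(s_i)-\ell'_{i,i+1}\big)}{\beta(s_i)}=:\Theta_i .
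\]
Suppose that $s_i=s_j$ with $i\in\{0,1\}$ and $j\in\{2,3\}$. Then $\Theta_i=\Theta_j$: the two fractions vanish if $i,j$ are adjacent, and they coincide if $i,j$ are opposite. So $\ell$ and $\D\ell$ have the common zero $s_i$, and $\Xi\wedge\D\Xi=0$. It follows that
\[
\Xi\wedge\D\Xi=(s_0-s_2)(s_0-s_3)(s_1-s_2)(s_1-s_3)\,\mathcal U
\]
with $\mathcal U$ analytic. It remains to show that $\mathcal U\ne0$ when all $s_i$ are equal.

Take $s_0=s_1=a$ and $s_2=s_3=a+\epsilon$. Configurations of this type are preserved by $\D$. For them
\[
\ell(s)=\int_a^{a+\epsilon}(s-t)\beta_E(t)\,\d t,\qquad \xi_2-\xi_1=\int_a^{a+\epsilon}(t,1)\beta(t)\,\d t=:g\,(\bar s,1).
\]
Thus $\bar s$ and the zero $s^\sharp$ of $\ell$ are the barycentres of $[a,a+\epsilon]$ for the weights $\beta$ and $\beta_E$. The barycentre for a weight $\varpi$ differs from the midpoint by $\frac{\epsilon^2}{12}\partial_s\log|\varpi|+O(\epsilon^3)$. Since $\beta_E/\beta=-q_E/2q$, we obtain
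\[
s^\sharp=\bar s+\frac{g^2}{12}\Big(q\,\frac{q_{sE}}{q_E}-q_s\Big)(\bar s,E)+O(g^3)
\]
as an analytic function of $(\bar s,g,E)$. As $\D\bar s=\D g=0$, this yields
\[
\D s^\sharp=\frac{g^2}{12}\,q\,\partial_s\partial_E\log|q_E|+O(g^3).
\]
Finally $|\Xi\wedge\D\Xi|=(\ell')^2|\D s^\sharp|$. Letting $\epsilon\to0$ we get $|\mathcal U|=\frac1{12}\beta_E^2\,\big|\partial_s\partial_E\log|q_E|\big|$, which is non-zero by (A2).
\end{proof}

\begin{Lemma}\label{lem_smooth}
There is an absolute constant $c>0$ with the following property. Let $R\ge1$ and $R^{-c}\le\rho\le1$. Let $W:\Z^2\to\C$ have finite support, with $\|W\|_2\lesssim1$ and $\|W\|_\infty\lesssim R^{-1/4}$. Let $K_E$ have the kernel
\[
a(\eta,\eta',E)\,\hat W\big(\xi(\eta,E)-\xi(\eta',E)\big),
\]
where $a$ vanishes unless $\eta,\eta'\in A_*$ and $|\eta-\eta'|\ge\rho$. Assume $|a|\lesssim1$ and $|\nabla a|\lesssim\rho^{-1}$ for $E$ in a neighbourhood of $I$. Then
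\[
\int_I\iint_{|\eta_1-\eta_3|\ge\rho}\big|(K_EK_E^*)(\eta_1,\eta_3)\big|^2\,\d\eta_1\,\d\eta_3\,\d E\lesssim R^{-c}.
\]
\end{Lemma}

\begin{proof}
In this proof every exponent $C$ is absolute. We replace the conditions $E\in I$ and $|\eta_1-\eta_3|\ge\rho$ by smooth majorants, the second one supported in $|\eta_1-\eta_3|\ge\rho/2$. Expanding the square gives an integral in $(\eta_0,\dots,\eta_3,E)$ of
\[
\hat W(G_{10})\hat W(G_{32})\,\overline{\hat W(G_{12})\hat W(G_{30})}
\]
against a bounded amplitude. For $\varrho\le\rho/10$ we split it smoothly into a part with $|\eta_0-\eta_2|\le2\varrho$ and a part with $|\eta_0-\eta_2|\ge\varrho$.

In the first part, by symmetry, it suffices to integrate $|\hat W(G_{10})\hat W(G_{32})|^2$. We take $(G_{10},G_{32},E)$ as variables, which costs $\rho^{-2}$ by (F1). The second components $g,g'$ of the two chords satisfy $|g-g'|\ge\rho/4$. The chords therefore determine $\kappa[\eta_0,\eta_0+g]$ exactly, and $\kappa[\eta_0,\eta_0+g,\eta_0+g']$ up to $O(\varrho/\rho)$. By (F2) they determine $E$ up to $O(\varrho/\rho)$. So the first part is $O(\varrho\rho^{-3})$.

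In the second part all differences $|\eta_i-\eta_j|$ are at least $\varrho$. We use the variables $E$, $Y=G_{12}$ and $M=G_{10}+G_{32}=G_{12}+G_{30}$. For fixed $M$ we write $G_{10}=\mathsf G(Y,E)$ and $F_M(G)=\hat W(G)\hat W(M-G)$. By (F1), the derivatives of $\mathsf G$ of order at most $4$ and the matrix $(\partial_Y\mathsf G)^{-1}$ are $O(\varrho^{-C})$. At fixed $M$ and $\mathsf G$ the point $Y$ moves with velocity $\Xi$. Hence $(\partial_Y\mathsf G)^{-1}\partial_E\mathsf G=-\Xi$, and the map
\begin{equation}\label{map}
(Y,E,E')\mapsto\big(\mathsf G(Y,E),\mathsf G(Y,E')\big)
\end{equation}
has the Jacobian
\[
\pm\det\partial_Y\mathsf G(Y,E)\,\det\partial_Y\mathsf G(Y,E')\ \Xi(Y,E)\wedge\Xi(Y,E').
\]
We cut the amplitude into $O(\varrho^{-C})$ pieces $\tilde a(M,Y,E)$, supported in cubes whose side is a large power of $\varrho$. By Lemma \ref{lem_curv} the Jacobian is $\gtrsim\varrho^C|E-E'|$ in modulus on each cube. We claim that for $0<\tau<1$
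\begin{equation}\label{TT}
\int\Big|\int F_M(\mathsf G(Y,E))\,\tilde a\,\d E\Big|^2\d Y\lesssim\varrho^{-C}\big(\tau\|F_M\|_2^2+\tau^{-C}\|F_M\|_2\|F_M\|_{H^{-1}(\T^2)}\big).
\end{equation}
To see this, expand the square. The region $|E-E'|\le2\tau$ gives the first term, by the Cauchy--Schwarz inequality in $Y$. The rest splits smoothly into $O((\varrho\tau)^{-C})$ pieces on which \eqref{map} is a diffeomorphism. Each piece has the form $\iint F_M(G)\overline{F_M(G')}k(G,G')\,\d G\,\d G'$ with $\|k\|_{C^1}\lesssim(\varrho\tau)^{-C}$. This gives the second term.

By Plancherel's theorem, $\int\|F_M\|_2^2\,\d M\lesssim1$ and
\[
\int\|F_M\|_{H^{-1}}^2\,\d M\lesssim\sum_{x,x'}\frac{|W(x)|^2|W(x')|^2}{\langle x-x'\rangle^2}\lesssim\|W\|_2^3\|W\|_\infty\lesssim R^{-1/4}.
\]
The second part is a sum of integrals of $F_M(\mathsf G)\overline{F_M(Y)}\,\tilde a$. By the Cauchy--Schwarz inequality and \eqref{TT}, the two parts together are
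\[
\lesssim\varrho\rho^{-3}+\varrho^{-C}\big(\tau+\tau^{-C}R^{-1/8}\big)^{1/2}.
\]
We choose first $\tau$ and then $\varrho$ as small negative powers of $R$, and finally we take $c$ small.
\end{proof}

\section{A one-way evolution}\label{sec_oneway}

\subsection{Definition and main estimate}

With $c$ from Lemma \ref{lem_smooth}, we fix an integer $N\ge\max(1000,120/c)$ and set
\[
\gamma_0=1-\frac1{10N},\qquad t_n=n^N,\qquad L_n=t_{n+1}-t_n\asymp t_n/n .
\]
Thus $t_n^{1-\gamma_0}=n^{1/10}$. Let $V$ satisfy \eqref{V}. Implicit constants depend on $V$ only through $\nu_0$ and $C$, and never on $n$ or $E$. A quantity is \emph{negligible} if it is $O(n^{-j})$ for every $j$.

Let $C_1=1+\sup|\kappa_\eta|$ and
\[
\Lambda_n=\{x\mid t_n\le x_1<t_{n+1}\},\quad B_n=\{x\in\Lambda_n\mid|x_2|\le10C_1t_n\},\quad V_n=1_{B_n}V1_{B_n}.
\]
Write $V_n$ in the form \eqref{V}. We call the scalar entries $W$ of its matrices the \emph{coefficients} of $V_n$. They are supported in $B_n$, with $\|W\|_\infty\lesssim t_n^{-\gamma_0}$ and $\|W\|_2\lesssim1$.

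Let $\psi(\eta,E)$ be a smooth vector in the range of $\pi(\xi(\eta,E))$. We take it supported in the interior of $A$, with $\|\psi\|^2=1/\partial_1\lambda$ for $\eta\in A_*$. Define
\[
(\E f)(x)=(2\pi)^{-1/2}\int e^{ix\cdot\xi(\eta,E)}\psi(\eta,E)f(\eta)\,\d\eta,\qquad T_n=\E^*V_n\E .
\]
We usually omit $E$ from the notation. We have $(H_0-E)\E f=0$, and by Plancherel's theorem $\E$ is uniformly bounded from $L^2(\R)$ to $\ell^2$ of each line $x_1=\mathrm{const}$. So $T_n$ is self-adjoint and
\begin{equation}\label{Tn}
\|V_n\E\|\lesssim t_n^{-\gamma_0}L_n^{1/2},\qquad\|T_n\|\lesssim t_n^{-\gamma_0}L_n\lesssim n^{-9/10}.
\end{equation}

Fix a large $n_1$. Let $A_{n_1}$ be the middle half of $A_*$, and let $A_{n+1}$ be the $5n^{-2}$-neighbourhood of $A_n$. All these intervals lie in $A_*$. We choose smooth functions $p_n,\tilde p_n$ with values in $[0,1]$ and with $j$-th derivatives $O(n^{2j})$, such that:
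\begin{itemize}
\item $p_n$ is supported in $A_{n+1}$ and equals $1$ on the $4n^{-2}$-neighbourhood of $A_n$;
\item $\tilde p_n$ is supported in the $n^{-2}$-neighbourhood of $A_n$ and equals $1$ on $A_n$.
\end{itemize}
Given $f_{n_1}\in C_c^\infty(A_{n_1})$, we define for each $E\in I$
\begin{equation}\label{rec}
f_{n+1}=f_n-ip_nT_nf_n .
\end{equation}
Then $f_n$ is supported in $A_n$. Since $\langle f_n,p_nT_nf_n\rangle=\langle f_n,T_nf_n\rangle$ is real,
\begin{equation}\label{norm}
\|f_{n+1}\|^2=\|f_n\|^2+\|p_nT_nf_n\|^2 .
\end{equation}
By \eqref{Tn}, the evolution from step $k$ to step $n$ is thus uniformly bounded on $L^2(A_k)$.

The recursion \eqref{rec} ignores scattering out of the arc. This scattering is measured by
\[
Q_n=t_n^{-1/2}(H_0-E-i/t_n)^{-1}(1-\Pi_n)V_n\E\tilde p_n ,
\]
where $\Pi_n$ is the Fourier multiplier $1_\Omega(\xi)p_n(\xi_2)\pi(\xi)$. Note that $\|Q_n\|\lesssim1$ by \eqref{Tn}.

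\begin{Proposition}\label{prop_leak}
One has $\int_I\|Q_nf_n\|^2\,\d E\lesssim n^{-4}$.
\end{Proposition}

For the rest of this section $n$ is large and fixed, and
\[
R=t_n,\qquad Q=Q_n,\qquad\omega=n^{-40},\qquad\rho=n^{-120},\qquad n_0=\lceil\sqrt n\,\rceil .
\]

\subsection{Wave packets}

Let $\phi\in C_c^\infty(-1,1)$ be real with $\|\phi\|_2=1$, and let $\phi_R=R^{1/4}\phi(R^{1/2}\,\cdot)$. The formula
\[
(\W f)(y,\zeta)=(2\pi)^{-1/2}\int e^{iy\eta}\phi_R(\eta-\zeta)f(\eta)\,\d\eta
\]
defines an isometry from $L^2(\R)$ to $L^2(\R^2)$. Only $\zeta\in A$ will occur. Suppose that $b$ is supported in $A$, that $b^{(j)}=O(n^{2j})$ for all $j$, and that $|x_1|\le3R$. Integration by parts then gives, for all $j$,
\begin{equation}\label{loc}
\Big|\int e^{ix\cdot\xi(\eta,E)-iy\eta}\,b(\eta)\phi_R(\eta-\zeta)\,\d\eta\Big|\lesssim_j\Big\langle\frac{x_2+\kappa_\eta(\zeta,E)x_1-y}{R^{1/2}}\Big\rangle^{-j}.
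\end{equation}

For a measurable set $\NN$ of triples $(y,\zeta,E)$, with sections $\NN_E$, put
\[
\m(\NN)=\int_I\|Q\W^*1_{\NN_E}\|_\HS^2\,\d E .
\]
This is a measure. We call a family $F_E\in L^2(\R)$ \emph{harmless} if there is a set $\NN$ with
\[
\m(\NN)\lesssim n^{-6}\qquad\text{and}\qquad\int_I\|(1-1_{\NN_E})\W F_E\|^2\,\d E\lesssim n^{-8}.
\]

We need two bounds for $Q$. In Fourier variables its kernel is a finite sum of terms $\hat W(\xi'-\xi(\eta,E))$, where $W$ is a coefficient of $V_n$. These terms are multiplied by bounded vectors and by the matrix $R^{-1/2}(h(\xi')-E-i/R)^{-1}(1-\Pi_n(\xi'))$. We apply Lemma \ref{lem_bragg} with $\delta=n^{-2}$ and with $B$ the $3n^{-2}$-neighbourhood of $A_n$. For every set $Z$ of the form \eqref{Z} this gives
\begin{equation}\label{QZ}
\int_I\|Q1_{Z_E}\|_\HS^2\,\d E\lesssim n^4r^{1/2}\sum_W\|W\|_2^2\lesssim n^4r^{1/2}.
\end{equation}

Next let $nR^{-1/2}\le r\le1$. For $y_\tau\in rR\Z$ and $s_\tau\in r\Z$ we define the \emph{$r$-cell} $\tau$ and its \emph{tube} $S_\tau$ by
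\begin{align*}
\tau&=\{(y,\zeta,E)\mid|y-y_\tau|\le rR,\ |\kappa_\eta(\zeta,E)-s_\tau|\le r\},\\
S_\tau&=\{x\mid|x_1|\le3R,\ |x_2+s_\tau x_1-y_\tau|\le10rR\}.
\end{align*}
The tube does not depend on $E$. By \eqref{loc}, the number $\m(\tau)$ changes negligibly if each $W$ is replaced by $1_{S_\tau}W$. Moreover $\|1_{S_\tau}W\|_2^2\lesssim R^{-2\gamma_0}L_nrR\lesssim r$. Functions in the range of $\W^*1_\tau$ are supported where $|\kappa_\eta-s_\tau|\lesssim r$. So the first inequality of \eqref{QZ}, with $g'=0$, yields
\begin{equation}\label{cell}
\m(\tau)\lesssim n^4r^{3/2}.
\end{equation}

\begin{Lemma}\label{lem_init}
The family $f_{n_0}$ is harmless.
\end{Lemma}

\begin{proof}
We have $f_{n_0}=f_{n_1}-i\sum_{k<n_0}p_k\E^*(V_k\E f_k)$, and $V_k\E f_k$ is supported in $|x|\lesssim R^{1/2}$. By \eqref{loc}, $\W f_{n_0}$ is negligible outside $|y|\le nR^{1/2}$. This set is covered by $O(1/r)$ cells with $r=nR^{-1/2}$. Now apply \eqref{cell}.
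\end{proof}

\subsection{Three ranges of scattering angles}

Take a standard even dyadic partition of unity
\[
1=\chi_\lo(g)+\sum_\theta\chi(g/\theta)+\chi_\hi(g).
\]
Here $\theta$ runs over the powers of $2$ in $[(\omega R)^{-1},\omega]$, and $\chi$ is supported in $\frac12\le|g|\le2$. The function $\chi_\lo$ is a bump of width $\asymp(\omega R)^{-1}$, and $\chi_\hi(g)=0$ for $|g|\le\omega/2$.

Let $n_0\le k<n$. We multiply the kernel of $T_k$ by these functions of $g=\eta-\eta'$, and obtain $T_k=T_k^\lo+\sum_\theta T_k^\theta+T_k^\hi$. Since $\omega\le k^{-2}$, the recursion becomes
\begin{equation}\label{rec2}
f_{k+1}=(1-iT_k^\lo)f_k-i\sum_\theta T_k^\theta f_k-ip_kT_k^\hi\tilde p_nf_k .
\end{equation}
The operator $T_k$ is a sum of boundedly many operators $K[W]$ with kernels
\[
b(\eta,E)\,\hat W\big(\xi(\eta,E)-\xi(\eta',E)\big)\,b'(\eta',E).
\]
Here $W$ is a coefficient of $V_k$, and $b,b'$ are fixed smooth functions supported in the interior of $A$. We define $K^\theta[W]$ and $K^\hi[W]$ by inserting the cut-offs above.

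The smallest angles act almost as a multiplication on wave packets.

\begin{Lemma}\label{lem_low}
There is a real function $\sigma_k(y,\zeta,E)$ such that $|\sigma_k|\lesssim k^{-9/10}$ and $\|\W T_k^\lo-\sigma_k\W\|\lesssim\omega^{-2}R^{-1/2}$.
\end{Lemma}

\begin{proof}
Let $\mathsf k(\zeta,g)=T_k^\lo(\zeta+g/2,\zeta-g/2)$ and $\sigma_k=\int e^{iyg}\mathsf k(\zeta,g)\,\d g$. This function is real because $T_k^\lo$ is self-adjoint. We have $\|W\|_1\lesssim R$, and $|g|\lesssim(\omega R)^{-1}$ on the support of $\mathsf k$. Hence $|\mathsf k|\lesssim R$ and $|\partial_\zeta\mathsf k|\lesssim R(1+R|g|)\lesssim R/\omega$. Now
\[
(\W T_k^\lo f)(y,\zeta)=(2\pi)^{-1/2}\int\d g\,e^{iyg}\int e^{iy\eta}\,\phi_R(\eta+g-\zeta)\,\mathsf k(\eta+g/2,g)\,f(\eta)\,\d\eta .
\]
Replace $\phi_R(\eta+g-\zeta)\mathsf k(\eta+g/2,g)$ by $\phi_R(\eta-\zeta)\mathsf k(\zeta,g)$. The difference is $O(R^{1/2}/\omega)$ in $L^2(\d\zeta)$, uniformly in $\eta$ and $g$. Plancherel's theorem in $y$ and integration in $g$ give the norm estimate.

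Finally, insert the series for $\hat W$ in $\sigma_k$ and integrate twice by parts in $g$. Since $\kappa(\zeta+g/2)-\kappa(\zeta-g/2)=g\kappa_\eta(\zeta)+O(g^3)$, we get
\[
|\sigma_k|\lesssim\sum_W\sum_x\frac{|W(x)|}{\omega R}\Big\langle\frac{y-x_2-\kappa_\eta(\zeta,E)x_1}{\omega R}\Big\rangle^{-2}\lesssim L_kt_k^{-\gamma_0}\lesssim k^{-9/10}.\qedhere
\]
\end{proof}

Intermediate angles act only along few tubes, which are the same for all energies.

\begin{Lemma}\label{lem_mid}
Each family $K^\theta[W]f_k$ is harmless.
\end{Lemma}

\begin{proof}
Put $r_\theta=\theta+(R\theta)^{-1}\in[R^{-1/2},2\omega]$ and $r=nr_\theta$. For any $W'$ supported in $|x_1|\le3R$ we have
\begin{equation}\label{Ktheta}
\|K^\theta[W']\|^2\lesssim\min(\theta^{-1},R\theta)\,\|W'\|_2^2\lesssim r_\theta^{-1}\|W'\|_2^2 .
\end{equation}
The bound with $\theta^{-1}$ is the Hilbert--Schmidt bound given by (F1). For the other one, each line $x_1=j$ contributes a convolution composed with bounded multiplications. Its kernel has $L^1$-norm $\lesssim\theta^{1/2}\|W'(j,\cdot)\|_2$, and we sum over $j$.

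For $s\in r\Z$ in a bounded range, define $W^s$ by multiplying $\hat W(G_1,g)$ by a smooth cut-off to the region
\[
|g|\asymp\theta,\qquad|G_1-sg|\lesssim r\theta .
\]
These regions have bounded overlap. We choose the cut-off equal to $1$ on all chords that occur in $1_\tau\W K^\theta$ when $\tau$ is an $r$-cell with $s_\tau=s$. This is possible because $\theta+R^{-1/2}\le r$. Then $1_\tau\W K^\theta[W]=1_\tau\W K^\theta[W^{s_\tau}]$. The functions $W_\tau=1_{S_\tau}W^{s_\tau}$ do not depend on $E$, and
\begin{equation}\label{sumW}
\sum_\tau\|W_\tau\|_2^2\lesssim\sum_s\|W^s\|_2^2\lesssim1 .
\end{equation}

We claim that, up to a negligible operator,
\begin{equation}\label{diag}
1_\tau\W K^\theta[W]=1_\tau\W K^\theta[W_\tau]\,\W^*1_{\tau^*}\W ,
\end{equation}
where $\tau^*$ is the cell $\tau$ enlarged by a fixed factor. First, $(r\theta)^{-1}\le R/n$, so $W^s$ is negligible in $\ell^1$ outside $|x_1|\le3R$. Next, $K^\theta[W']=K[W'']$, where $W''$ is the convolution of $W'$ in $x_2$ with a Schwartz kernel of width $1/\theta\le rR/n$. Also $R^{1/2}\le rR/n$. By \eqref{loc} we may therefore discard the part of $W^{s_\tau}$ outside $S_\tau$. For the same reason we may discard the incoming packets $(y',\zeta')$ with $|\kappa_\eta(\zeta',E)-s_\tau|\lesssim r$ and $|y'-y_\tau|\gg rR$. Incoming packets with other slopes contribute nothing, since $|\eta-\eta'|\le2\theta$. This proves \eqref{diag}. By \eqref{loc} again, the region $|y|\gg R$ contributes negligibly, so only $O(r^{-2})$ cells matter.

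Let $\NN$ be the union of the cells with $\|W_\tau\|_2^2\ge n^{-8}r_\theta$. By \eqref{sumW} and \eqref{cell},
\[
\m(\NN)\lesssim n^8r_\theta^{-1}\cdot n^4(nr_\theta)^{3/2}\lesssim n^{14}\omega^{1/2}=n^{-6}.
\]
On the other cells we use \eqref{diag} and \eqref{Ktheta}. Up to a negligible term, they contribute $\lesssim n^{-8}\sum_\tau\|1_{\tau^*}\W f_k\|^2\lesssim n^{-8}$ to the squared norm.
\end{proof}

Large angles send the wave into few short intervals, which depend on the energy.

\begin{Lemma}\label{lem_high}
With $K=p_kK^\hi[W]\tilde p_n$, the family $Kf_k$ is harmless.
\end{Lemma}

\begin{proof}
Partition $\R$ into intervals $\alpha$ of length $\rho$. For each $E$, let $O_E$ be the union of those with $\|1_\alpha K\|_\HS\ge n^{-4}$. Let $\NN$ be the set where $\operatorname{dist}(\zeta,O_E)\le R^{-1/2}$. Outside $\NN_E$ we have $\W Kf_k=\W(1-1_{O_E})Kf_k$.

We decompose $(1-1_{O_E})KK^*(1-1_{O_E})$ into blocks. The blocks of equal or adjacent intervals form an operator of norm at most $3n^{-8}$. In all other blocks $|\eta_1-\eta_3|\ge\rho$. Lemma \ref{lem_smooth} applies to them, because $t_k\ge R^{1/2}$ and $\rho\ge R^{-c}$. Hence
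\[
\int_I\|(1-1_{O_E})K\|^2\,\d E\lesssim n^{-8}+R^{-c/2}\lesssim n^{-8}.
\]

It remains to bound $\m(\NN)$. Let $3\alpha$ be the interval concentric with $\alpha$ and three times as long. Then
\[
\m(\NN)\le n^8\int_I\sum_\alpha\|1_\alpha K\|_\HS^2\,\|Q1_{3\alpha}\|_\HS^2\,\d E .
\]
In the integral of $|K(\eta,\eta')|^2$ we take $G'=(G_1',g')=\xi(\eta',E)-\xi(\eta,E)$ as variable. By (F1) this costs $\omega^{-1}$. Suppose that $\eta\in\alpha$, $\eta'\in\operatorname{supp}\tilde p_n$ and $\tilde\eta\in3\alpha\cap\operatorname{supp}\tilde p_n$. Then $\tilde\eta$ and $\tilde\eta+g'$ lie within $3n^{-2}$ of $A_n$, and $\kappa[\tilde\eta,\tilde\eta+g']=G_1'/g'+O(\rho)$. So $(\tilde\eta,E)$ belongs to a set $Z(G')$ of the form \eqref{Z} with $r\asymp\rho$. By \eqref{QZ},
\[
\m(\NN)\lesssim n^8\omega^{-1}\int|\hat W(-G')|^2\int_I\|Q1_{Z(G')_E}\|_\HS^2\,\d E\,\d G'\lesssim n^{12}\omega^{-1}\rho^{1/2}=n^{-8}.\qedhere
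\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_leak}]
We apply $\W$ to \eqref{rec2}, use Lemma \ref{lem_low}, and iterate from $n_0$ to $n$. The products of the factors $|1-i\sigma_k|=(1+\sigma_k^2)^{1/2}$ are bounded. We thus obtain the pointwise inequality
\[
|\W f_n|\lesssim\sum_F|\W F|+\mathsf r,\qquad\|\mathsf r\|_2\lesssim n\omega^{-2}R^{-1/2}\le n^{-2}.
\]
The sum runs over the harmless families of Lemmas \ref{lem_init}, \ref{lem_mid} and \ref{lem_high}. There are $O(n\log n)$ of them. Let $\NN$ be the union of their exceptional sets. Then $\m(\NN)\lesssim n^{-4}$ and $\int_I\|(1-1_{\NN_E})\W f_n\|^2\,\d E\lesssim n^{-4}$. The statement now follows from
\[
\|Qf_n\|\le\|Q\W^*1_{\NN_E}\|_\HS\,\|f_n\|+\|Q\|\,\|(1-1_{\NN_E})\W f_n\| .\qedhere
\]
\end{proof}

\section{Proof of the main theorem}\label{sec_proof}

We first turn the sequence $(f_n)$ into an approximate eigenfunction of $H=H_0+V$. A variant of Cook's argument then produces vectors with explicit spectral measures.

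\subsection{Approximate eigenfunctions}

Let $\vartheta_n$ be the indicator function of $\{x_1\ge t_n\}$, and set
\[
w=\sum_{n\ge n_1}1_{\Lambda_n}\E f_n=\vartheta_{n_1}\E f_{n_1}+\sum_{n\ge n_1}\vartheta_{n+1}\E(f_{n+1}-f_n).
\]
Then $(H-E)w=e_*+\sum_n(d_n+d_n')$, where $e_*=[H_0,\vartheta_{n_1}]\E f_{n_1}$ and
\[
d_n=V_n\E f_n+[H_0,\vartheta_{n+1}]\E(f_{n+1}-f_n),\qquad d_n'=(V1_{\Lambda_n}-V_n)\E f_n .
\]

\begin{Lemma}\label{lem_d}
One has $\|d_n'\|\lesssim t_n^{-\gamma_0}$ and
\[
\|(H_0-E-i/t_n)^{-1}d_n\|\lesssim t_n^{1/2}\big(n^{-7/5}+\|Q_nf_n\|\big).
\]
\end{Lemma}

\begin{proof}
Let $x\in\Lambda_n$ with $|x_2|\ge10C_1t_n-\nu_0$, and let $x'\in B_k$ with $k<n$. Then $|x_2-x_2'|\ge3C_1|x_1-x_1'|$ and $|x_2-x_2'|\ge n^3$. By non-stationary phase, the kernel of $\E p_k\E^*$ at $(x,x')$ is $O\big((n^2/|x_2-x_2'|)^j\big)$ for all $j$. The function $\E f_{n_1}$ also decays rapidly at such $x$. By \eqref{rec}, $\E f_n$ is therefore negligible in $\ell^2$ of this region. What remains of $d_n'$ comes from $O(1)$ lines $x_1=\mathrm{const}$ near the sides of $\Lambda_n$. This proves the first bound.

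Next let $u$ be supported on a line $x_1=j$. With $\kappa$ and $\psi$ evaluated at $(\xi_2,E)$, define
\[
\hat z(\xi)=p_n(\xi_2)\Big(\frac{1_\Omega(\xi)\pi(\xi)}{\lambda(\xi)-E}-\frac{i\,\psi\psi^*}{1-e^{-i(\xi_1-\kappa)}}\Big)\hat u(\xi).
\]
The poles at $\xi_1=\kappa$ cancel by the normalization of $\psi$, so $\|z\|\lesssim\|u\|$. Summing a geometric series in $x_1$, we find
\[
(H_0-E)\big(z+1_{\{x_1\ge j\}}\E(ip_n\E^*u)\big)=\Pi_nu .
\]
If $t_n\le j<t_{n+1}$, we can replace $1_{\{x_1\ge j\}}$ by $\vartheta_{n+1}$, at the cost of changing $z$ by $O(L_n^{1/2}\|u\|)$. We apply this to each line of $V_n\E f_n$ and sum over $j$. In view of \eqref{rec} and \eqref{Tn} this gives
\[
d_n=(1-\Pi_n)V_n\E f_n+(H_0-E)z',\qquad\|z'\|\lesssim L_n\|V_n\E f_n\|\lesssim t_n^{1/2}n^{-7/5}.
\]
The second bound follows from the definition of $Q_n$.
\end{proof}

Fix $\chi_1\in C_c^\infty(\frac12,3)$ equal to $1$ on $[\frac34,2]$, so that $\chi_1(x_1/t_n)d_n=d_n$. Set
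\[
z_n=-\chi_1(x_1/t_n)(H_0-E-i/t_n)^{-1}d_n,\qquad e_n=d_n+d_n'+(H-E)z_n .
\]
The function $u_E=w+\sum_nz_n$ then satisfies
\begin{equation}\label{approx}
(H-E)u_E=e_*+\sum_ne_n .
\end{equation}
Fix $a\in C_c^\infty(I)$. For a vector-valued function $e$ of $E$ we write $\check e(t)=\int e^{-itE}a(E)e(E)\,\d E$.

\begin{Lemma}\label{lem_cook}
One has $\int_\R\|\check e_n(t)\|\,\d t\lesssim n^{-6/5}$.
\end{Lemma}

\begin{proof}
The commutator of $H_0$ with $\chi_1(x_1/t_n)$ is $O(1/t_n)$, and $\|V\chi_1(x_1/t_n)\|\lesssim t_n^{-\gamma_0}$. Therefore
\[
\|e_n\|\lesssim\|d_n'\|+t_n^{-\gamma_0}\|(H_0-E-i/t_n)^{-1}d_n\| .
\]
By Lemma \ref{lem_d} and Proposition \ref{prop_leak}, $\|e_n\|_{L^2(I;\ell^2)}\lesssim t_n^{-1/2}n^{-13/10}$. By the Cauchy--Schwarz inequality and Plancherel's theorem, the times $|t|\le t_nn^{1/5}$ contribute $O(n^{-6/5})$.

For larger times we differentiate in $E$. A derivative of $\E$ costs a factor $O(t_k)$ on $\Lambda_k$, so $\|\partial_E^jT_k\|\lesssim_jt_k^jk^{-9/10}$. The evolution \eqref{rec} is uniformly bounded, and $\sum_{k\le n}k^{-9/10}\lesssim n^{1/10}$. Leibniz' rule thus gives $\|\partial_E^jf_n\|\lesssim_j(t_nn^{1/10})^j$, and then $\|\partial_E^je_n\|\lesssim_jt_n^2(t_nn^{1/10})^j$. After repeated integration by parts, the times $|t|\ge t_nn^{1/5}$ contribute negligibly.
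\end{proof}

\subsection{Spectral measures and proof of Theorem \ref{thm_main}}

\begin{proof}[Proof of Theorem \ref{thm_crit}]
Take orthonormal initial data $f_{n_1}^1,\dots,f_{n_1}^l\in C_c^\infty(A_{n_1})$. By \eqref{norm} and \eqref{Tn}, the Gram matrices $\big(\langle f_n^i,f_n^j\rangle\big)$ increase to a bounded matrix $\mathcal G(E)\ge1$. The rate of convergence depends on $V$ only through the constants in \eqref{V}. By Lemma \ref{lem_cook} each initial datum defines a vector
\[
\Upsilon=i\int_\R e^{itH}\Big(\check e_*(t)+\sum_n\check e_n(t)\Big)\d t\in\ell^2 .
\]
We claim that
\begin{equation}\label{measure}
\langle\Upsilon^i,e^{-itH}\Upsilon^j\rangle=2\pi\int e^{-itE}|a(E)|^2\,\mathcal G_{ij}(E)\,\d E ,
\end{equation}
where the scalar product is linear in its second argument.

Assume first that $V$ has finite support. Then $f_n=f_\infty$ and $z_n=e_n=0$ for all $n$ from some $n_2$ on. The difference $u_E-\vartheta_{n_2}\E f_\infty$ is a smooth $\ell^2$-valued function of $E$. Hence
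\[
\check u(t)=\vartheta_{n_2}e^{-itH_0}\Phi+o(1)\quad\text{as }|t|\to\infty,\qquad\Phi=\int a(E)\,\E f_\infty\,\d E .
\]
The function $\hat\Phi$ is smooth, takes values in the range of $\pi$, and is supported where $\partial_1\lambda>0$. By non-stationary phase, $\check u(t)\to0$ as $t\to-\infty$, and $\check u(t)-e^{-itH_0}\Phi\to0$ as $t\to+\infty$. By \eqref{approx}, $\Upsilon$ is the integral over $\R$ of the derivative of $e^{itH}\check u(t)$. Therefore
\[
\Upsilon=\lim_{t\to+\infty}e^{itH}e^{-itH_0}\Phi .
\]
The left side of \eqref{measure} thus equals $\langle\Phi^i,e^{-itH_0}\Phi^j\rangle$. This equals the right side by Plancherel's theorem and the normalization of $\psi$.

For general $V$ we apply this case to $1_{\{|x|\le\varrho\}}V1_{\{|x|\le\varrho\}}$ and let $\varrho\to\infty$. These operators satisfy \eqref{V} uniformly and converge to $V$ in norm. For fixed $n$, the functions $f_n$ and $z_n$ are eventually independent of $\varrho$, and $e_n$ converges in $C^\infty(I;\ell^2)$. The bound of Lemma \ref{lem_cook} and the convergence of the Gram matrices are uniform in $\varrho$. So both sides of \eqref{measure} converge, and the claim follows.

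By \eqref{measure}, the matrix spectral measure of $\Upsilon^1,\dots,\Upsilon^l$ is $2\pi|a|^2\mathcal G\,\d E$. It is absolutely continuous, and its density has rank $l$ wherever $a\ne0$. Since $l$ and $a$ are arbitrary, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Put $\alpha(\e)=m(\e)/m(o(\e))$. In $\ell^2$, the operator $H$ is the sum of the multiplication by $U(\x)+\sum_{o(\e)=\x}\alpha(\e)$ and of the hopping terms $-\sqrt{\alpha(\e)\alpha(\bar\e)}$. The same formula with $m_0$ and $U_0$ gives $H_0$. By \eqref{hyp}, the difference $V=H-H_0$ satisfies \eqref{V}.

By Sard's theorem, Proposition \ref{prop_generic} and Fubini's theorem, almost every $E_*\in\Sigma_0$ is the energy of an admissible point. The first assertion now follows from Theorem \ref{thm_crit}.

Under the hypothesis of the second assertion, $P$ is a polynomial in $E$ alone times the simple irreducible factor which defines $\B_0$. For $\xi$ in a dense subset of $\T^2$, all roots of this factor are simple eigenvalues of $h(\xi)$. Hence $\sigma(H_0)$ is the union of $\overline{\Sigma_0}$ and of the flat bands, and $\sigma(H_0)\setminus\Sigma_0$ is finite. As $V$ is compact, the absolutely continuous parts of both $H$ and $H_0$ are carried by $\Sigma_0$. By the first assertion, applied to $H$ and to $H_0$, both have infinite multiplicity almost everywhere on $\Sigma_0$. They are therefore unitarily equivalent.
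\end{proof}

\end{document}
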